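\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\overline{\mathcal{O}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
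\newcommand{\bchi}{{\boldsymbol{\chi}}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Small values of sections of semiabelian schemes]
{The relative conjectures \\ of Manin--Mumford and Bogomolov \\
for semiabelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $S$ be a smooth irreducible quasi-projective variety over
$\Qbar \subset \CC$, and let
\[
0 \longrightarrow \Gm^t \longrightarrow G \longrightarrow A \longrightarrow 0
\]
be an extension of an abelian scheme over $S$ by a split torus.
Let $s$ be a section of $G$, and $P$ its image in $A(S)$.
The push-out of $G$ by a character $\chi \in \ZZ^t$ is classified by a section
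$Q_\chi$ of the dual abelian scheme $A^\vee$, and $s$ induces a nowhere vanishing
section $s_\chi$ of $(P,Q_\chi)^*\PP$, where $\PP$ is the Poincar\'e bundle.
Fix a symmetric, rigidified and relatively ample line bundle $L$ on $A$.
For $x \in S(\Qbar)$, the canonical height of $s(x)$ is
\[
h_s(x) = \hat h_L(P(x)) + \sum_{i=1}^t \sum_v
\frac{[F_v:\QQ_v]}{[F:\QQ]} \bigl| \log \Vert s_{\epsilon_i}(x) \Vert_v \bigr| .
\]
Here $\epsilon_1, \ldots, \epsilon_t$ is the standard basis of $\ZZ^t$,
$v$ runs over the places of a number field $F$ of definition, and
$\Vert\cdot\Vert_v$ is the canonical metric of $\PP$.
This height vanishes exactly when $s(x)$ is torsion.
We say that $s$ has {\em dense small values} if
$\{ x \in S(\Qbar) \mid h_s(x) \leq \varepsilon \}$ is Zariski dense for all
$\varepsilon > 0$.

We attach three integers to $s$. Let $g(s)$ be the dimension of the Zariski closure
of $\ZZ P$ in the generic fiber of $A$, and $2r(s)$ the generic rank of the Betti map
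of $P$ (see \S\ref{sec:small}). Thus $r(s) \leq g(s)$.
To define the third, we work over the geometric generic point of $S$.
Replacing $s$ by a multiple and $A$ by an abelian subvariety, we assume that $P$
{\em generates} $A$, i.e., that $\ZZ P$ is Zariski dense.
A homomorphism $f : A \to A^\vee$ is called {\em isotropic} if $(1,f)^*\PP$ is trivial.
We then write $\rho_f$ for the trivialization compatible with the rigidification.
Let $\Lambda(s)$ be the set of $\chi \in \ZZ^t$ such that
\[
m Q_\chi = f(P) \quad\text{and}\quad s_\chi^{\otimes m} = \rho_f(P)
\]
for some $m \geq 1$ and some isotropic $f$.
Since $\rho_{f+f'} = \rho_f \otimes \rho_{f'}$ and
$\rho_f(aP) = \rho_f(P)^{\otimes a^2}$, this is a subgroup, and it does not depend
on the multiple of $s$ chosen above. We put
\[
t(s) = t - \rank \Lambda(s).
\]
If only $f = 0$ were allowed, $g(s) + t(s)$ would be the dimension of the algebraic
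group generated by $s$. A non-zero $f$ gives a Ribet section
(\cite{JR}, \cite{Be}). Our main result is the following.

\begin{MainTheorem}
\label{thm:main}
If $s$ has dense small values, then $\dim S \geq r(s) + t(s)$.
\end{MainTheorem}

A subvariety of $G$ is covered by this statement: take its smooth locus as the base,
and the tautological section as $s$.
Recall that the relative Bogomolov conjecture for abelian schemes \cite{DGHrel}
predicts $\dim S \geq g(s)$ if $t = 0$ and $s$ has dense small values.

\begin{MainCorollary}
\label{cor:main}
The inequality $\dim S \geq g(s) + t(s)$ holds in each of the following cases.
\begin{enumerate}
\item The points $x \in S(\Qbar)$ with $s(x)$ torsion are Zariski dense.
\item The section $s$ has dense small values, and the geometric generic fiber of $A$
is isogenous to a product of elliptic curves.
\item The section $s$ has dense small values, and the relative Bogomolov conjecture
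is true for abelian schemes over $\Qbar$.
\end{enumerate}
\end{MainCorollary}

Over a curve, no hypothesis on $A$ is needed as soon as $t(s)$ is positive.

\begin{MainCorollary}
\label{cor:curve}
Suppose that $S$ is a curve, $P$ is not torsion, and $t(s) > 0$.
Then $\{ x \in S(\Qbar) \mid h_s(x) \leq \varepsilon \}$ is finite for some
$\varepsilon > 0$.
\end{MainCorollary}

Case (1) of Corollary~\ref{cor:main} is Pink's relative Manin--Mumford conjecture
\cite{Pi} for semiabelian schemes over $\Qbar$, with the correction that Bertrand's
counterexample requires (\cite{Be}, \cite{BE}).
It was proved for semiabelian surfaces over a curve by Bertrand, Masser, Pillay and
Zannier \cite{BMPZ}, and for $t = 0$ by Gao and Habegger \cite{GH}.
Case (2) gives, in particular, the Bogomolov form of the theorem of \cite{BMPZ}.
For $t = 0$ it is due to K\"uhne \cite{KuRel}, following DeMarco and Mavraki \cite{DM}.
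The Bogomolov conjecture for a single semiabelian variety is a theorem of David and
Philippon \cite{DP}, and Han, Luo and Yu \cite{HLY} have a relative statement for
fiber powers of a family of subvarieties.
We use the theorems of \cite{GH} and \cite{KuRel} to pass from Theorem~\ref{thm:main}
to Corollary~\ref{cor:main}. We do not prove the abelian conjecture assumed in (3).

For a non-degenerate section, we show that the small values are equidistributed with
respect to many measures at once, and we compare these measures.
Comparing limit measures goes back to Ullmo \cite{Ul} and Zhang \cite{Zh}.
The idea of handling the toric part of the height by a sequence of auxiliary line
bundles is K\"uhne's \cite{KuSemi}.
A degenerate section is reduced to a base of smaller dimension by the mixed
Ax--Schanuel theorem, as Gao \cite{Ga} did for abelian schemes.
In our case the necessary quotient exists only after $s$ has been divided by
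Ribet sections.

\section{Review of adelic line bundles on quasi-projective varieties}
\label{sec:adelic}

We collect what we need from the theory of Yuan and Zhang \cite{YZ}.
Let $K \subset \CC$ be a totally imaginary number field over which our data are defined,
and put $n = \dim S$. We write adelic $\QQ$-line bundles on $S$ additively.
Such a bundle $\ov E$ has a height function $h_{\ov E}$, a continuous metric on $S(\CC)$,
and a geometric part $\wt E$. Differences of nef bundles are called integrable.
For integrable bundles there are multilinear intersection numbers
$\ov E_0 \cdots \ov E_n$ and $\wt E_1 \cdots \wt E_n$.
Heights and arithmetic intersection numbers are normalized so as not to depend on $K$.
A sequence in $S(\Qbar)$ is {\em generic} if each proper closed subset contains only
finitely many of its terms.

\begin{Theorem}[{\cite[\S4.1, \S\S5.2--5.4, \S6.1]{YZ}}]
\label{thm:YZ}
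Let $\ov E$ and $\ov F$ be nef.
\begin{enumerate}
\item We have $h_{\ov E} \geq 0$, and intersection numbers of nef bundles are
non-negative.
\item If $\wt E^n > n \wt E^{n-1} \cdot \wt F$, then $h_{\ov E} - h_{\ov F}$ is bounded
below on a dense open subset. If $\ov E^{n+1} > (n+1) \ov E^n \cdot \ov F$, then
$h_{\ov E} - h_{\ov F} \geq 0$ on a dense open subset.
\item If $\wt E^n > 0$ and $\{x_j\}$ is generic, then
$\ov E^{n+1} \leq (n+1) \wt E^n \liminf_j h_{\ov E}(x_j)$.
\item We have $\int_{S(\CC)} c_1(\ov E)^n = \wt E^n$.
\item A symmetric rigidified line bundle $M$ on an abelian scheme over $S$ has a unique
adelic extension $\ov M$ with $[2]^* \ov M = 4 \ov M$. It induces the canonical metrics
on the fibers, and it is nef if $M$ is relatively ample.
\end{enumerate}
\end{Theorem}

By polarization, (4) holds for mixed products of integrable bundles.
By uniqueness, the extension in (5) commutes with tensor products and with pull-back by
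homomorphisms. In particular, $\rho_f$ has norm $1$ at every place.

For $x \in S(\Qbar)$, let $\delta_x$ be the uniform probability measure on the
$\Gal(\Qbar/K)$-orbit of $x$ in $S(\CC)$.
Let $\varphi$ be the sum of a constant and a smooth function with compact support on
$S(\CC)$. Changing the archimedean metrics of the trivial bundle, we obtain an
integrable bundle $\OO(\varphi)$ with
\[
h_{\OO(\varphi)}(x) = \int \varphi \, d\delta_x
\quad\text{and}\quad
\ov E^n \cdot \OO(\varphi) = \int_{S(\CC)} \varphi \, c_1(\ov E)^n .
\]
We use the normalization $dd^c = (\sqrt{-1}/\pi) \partial \ov\partial$.

\begin{Lemma}
\label{lem:max}
Let $\ov D$ be an adelic line bundle, and $u$ a nowhere vanishing section of it on $S$.
There is an adelic extension $|\ov D|$ of the trivial bundle with
\[
-\log \Vert 1 \Vert_v = \bigl| \log \Vert u \Vert_v \bigr|
\]
for all $v$. Its geometric part is unchanged if $u$ is multiplied by a constant.
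If $\ov E + \ov D$ and $\ov E - \ov D$ are nef, then so is $\ov E + |\ov D|$.
\end{Lemma}

\begin{proof}
Choose a quasi-projective model $\mathcal U$ of $S$ on which the bundles are defined and
$u$ is a generator. Let $\ov{\mathcal E}^+$ and $\ov{\mathcal E}^-$ be hermitian line
bundles on a projective model of $\mathcal U$, identified with each other over
$\mathcal U$. After a blowing-up outside $\mathcal U$, their sum $\mathcal E$ in the
sheaf of rational sections is invertible. We give $\mathcal E$ the minimum of the two
metrics. In terms of arithmetic divisors, this operation is the maximum.
It is monotone and homogeneous, and it commutes with adding an arithmetic Cartier
divisor. Hence it takes two Cauchy sequences for the boundary topology to a Cauchy
sequence. To keep the metrics smooth, we use at the $j$-th term a regularized maximum
that exceeds the maximum by at most $1/j$.
Applying this to $\ov D$ and $-\ov D$, both trivialized by $u$, we get $|\ov D|$.
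Its geometric part depends only on the divisors of $u$ on the generic fibers of the
models.

Suppose that $\ov{\mathcal E}^\pm$ are nef. The metric of $\mathcal E$ is semipositive,
since a regularized maximum of plurisubharmonic functions is plurisubharmonic.
On any integral curve of the model, vertical or horizontal, one of the two maps
$\mathcal E^\pm \to \mathcal E$ is non-zero, and both have norm at most $1$.
So $\ov{\mathcal E}$ is nef. Thus the operation preserves limits of nef models, that is,
strongly nef bundles. Finally, if $\ov E \pm \ov D$ are nef, there is by definition a
strongly nef $\ov F$ such that $a(\ov E \pm \ov D) + \ov F$ are strongly nef for all
$a \geq 1$. Their maximum is $a(\ov E + |\ov D|) + \ov F$.
\end{proof}

\section{Small values of a non-degenerate section}
\label{sec:small}

Let $\VV = \VV(s)$ be the rational Hodge realization of the $1$-motive $[\ZZ \to G]$
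given by $s$ (\cite[\S10]{De3}). Its fiber at $x \in S(\CC)$ is spanned by the pairs
$(l,a) \in \Lie G_x \times \ZZ$ with $\exp l = a s(x)$, and
$F^0_x$ is the kernel of $\VV_{x,\CC} \to \Lie G_x$. We have
\[
W_{-2} = \QQ(1)^t, \quad W_{-1} = H_1(G_x,\QQ), \quad
\gr_{-1} = H := H_1(A_x,\QQ), \quad \gr_0 = \QQ .
\]
We trivialize $\VV$ on the universal cover of $S(\CC)$, and fix a flat integral vector
$e_0$ lifting $1 \in \gr_0$.
The real vector space $W_{-1,\RR} + W_{-2,\CC}$ maps isomorphically onto $\Lie G_x$.
Hence it contains a unique vector $b(x)$ with
\[
e_0 - b(x) \in F^0_x .
\]
The map $b$ is real analytic, and its fibers are complex analytic.
We say that $s$ is {\em non-degenerate} if $b$ is an immersion at some point.
The image $b_P$ of $b$ in $H_\RR$ is the Betti map of $P$.

Put $r = r(s)$ and $k = n - r$. Let $\Omega \subseteq S(\CC)$ be the dense open set on
which $b_P$ has rank $2r$. The local fibers of $b_P$ in $\Omega$ are complex manifolds
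of dimension $k$, which we call {\em leaves}.
We set $\ov N = (k+1) P^* \ov L$ and $\omega = c_1(\ov N)$.
Then $\omega$ is a semipositive $(1,1)$-form, it is the pull-back by $b_P$ of a constant
alternating form, and its kernel is that of $db_P$ (\cite[\S2]{DGH}).
Consequently $\omega^{r+1} = 0$, and $\omega^r$ vanishes outside $\Omega$.
Locally on $\Omega$, the form $\omega^r$ is the pull-back of a volume form $d\xi$ on the
space of leaves.

For $\chi \in \ZZ^t$, we put $\lambda_\chi = -\log \Vert s_\chi \Vert$ on $S(\CC)$, and
we define $\lambda_c$ for $c \in \RR^t$ by linearity.
The logarithm of the canonical norm is a continuous homomorphism on $G_x(\CC)$, so it
vanishes on the compact subgroup $\exp(W_{-1,\RR})$.
Choose a real linear projection of $W_{-1,\RR} + W_{-2,\CC}$ onto
$W_{-2,\CC} = \CC^t$ that maps $W_{-1,\RR}$ to $W_{-2,\RR} = (\sqrt{-1}\,\RR)^t$.
Let $w$ be the image of $-b$ under this projection, and $w_\chi = \chi \cdot w$. Then
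\[
\lambda_\chi = \operatorname{Re} w_\chi .
\]
Along a leaf, $b + w$ is a constant vector $v$, and $w(x)$ is the image of $v - e_0$ in
$\Lie G_x$. Therefore $w$ is holomorphic on each leaf.

Let $\bchi = (\chi_1, \ldots, \chi_k)$ be a $k$-tuple of characters.
We say that $\bchi$ is {\em regular} at $x \in \Omega$ if
$w_{\chi_1}, \ldots, w_{\chi_k}$ are local coordinates at $x$ on the leaf through $x$.
If moreover $\lambda_{\chi_i}(x) = 0$ for all $i$, we call $x$ a {\em regular zero} of
$\bchi$. We apply Lemma~\ref{lem:max} to $\ov D_\chi = (P,Q_\chi)^* \ov\PP$ and
$s_\chi$, and put
\[
\ov T_\bchi = \sum_{i=1}^k |\ov D_{\chi_i}|, \qquad
\mu_\bchi = \omega^r \wedge \Bigl( dd^c \sum_{i=1}^k |\lambda_{\chi_i}| \Bigr)^k .
\]

After replacing $L$ by a power, we can find a symmetric, rigidified and relatively ample
$L'$ on $A^\vee$ such that $(L \boxtimes L') \otimes \PP^{\pm 1}$ are relatively ample.
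Pulling back by $(mP, Q_\chi)$, we see that
$m^2 P^* \ov L + Q_\chi^* \ov{L'} \pm m \ov D_\chi$ are nef for every $m \geq 1$.
Put $\ov M = \sum_i Q_{\chi_i}^* \ov{L'}$. By Lemma~\ref{lem:max},
\begin{equation}
\label{eq:Hm}
\ov H_m = m \ov N + \ov T_\bchi + \frac1m \ov M \quad\text{is nef for all $m \geq 1$.}
\end{equation}
In particular, $\ov T_\bchi$ is integrable, and the total mass of $\mu_\bchi$ is
$V_\bchi = \wt N^r \cdot \wt T_\bchi^k$.

\begin{Proposition}
\label{prop:measure}
\begin{enumerate}
\item The measure $\mu_\bchi$ is non-negative, and it is concentrated on the set of
regular zeros of $\bchi$. Near a regular zero, it is a positive constant multiple of the
measure $d\xi \, d\theta_1 \cdots d\theta_k$ on the manifold
$\{ \lambda_{\chi_1} = \cdots = \lambda_{\chi_k} = 0 \}$, where
$\theta_i = \operatorname{Im} w_{\chi_i}$.
In particular, $V_\bchi > 0$ if and only if $\bchi$ has a regular zero.
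\item If $s$ is non-degenerate, then some $\bchi$ has a regular zero.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Put $u = \sum_i |\lambda_{\chi_i}|$ and
$u_\eta = \sum_i (\lambda_{\chi_i}^2 + \eta^2)^{1/2}$.
Locally, all these functions become plurisubharmonic after adding one fixed smooth
function, and $u_\eta \to u$ uniformly as $\eta \to 0$.
By \cite{BT}, the current $(dd^c u)^k$ has measure coefficients and is the weak limit of
$(dd^c u_\eta)^k$. Since $\omega^r$ vanishes outside $\Omega$, the measure $\mu_\bchi$
has no mass there.

Let $\varphi$ be a test function supported in a chart of $\Omega$ with leaves
$\mathcal L_\xi$. Fubini's theorem gives
\[
\int \varphi \, \omega^r \wedge (dd^c u_\eta)^k =
\int \Bigl( \int_{\mathcal L_\xi} \varphi \, (dd^c u_\eta)^k \Bigr) d\xi .
\]
On each leaf, $u_\eta$ is plurisubharmonic. The inner integrals are uniformly bounded by
the Chern--Levine--Nirenberg inequality, with cut-off functions chosen on the ambient
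chart. By dominated convergence, the same formula holds for $u$.

It remains to describe $(dd^c u)^k$ on a connected leaf.
If $dw_{\chi_1} \wedge \cdots \wedge dw_{\chi_k}$ vanishes identically there, then so
does every $(dd^c u_\eta)^k$. Otherwise, the zero locus of this form is a proper
analytic subset, which has no mass by \cite{BT}.
Outside it, the $w_{\chi_i}$ are local coordinates and
$u = \sum_i |\operatorname{Re} w_{\chi_i}|$. So $(dd^c u)^k$ is a fixed positive
multiple of the Lebesgue measure on $(\sqrt{-1}\,\RR)^k$.

\medskip
(2) By real analyticity, $b$ is an immersion at some $x \in \Omega$.
Then $w$ is an immersion on the leaf through $x$, so some $\bchi$ is regular at $x$.
The map $(\lambda_{\chi_1}, \ldots, \lambda_{\chi_k})$ is open near $x$.
Hence there are positive rational numbers $a_i$ such that a regular zero appears when
each $s_{\chi_i}$ is replaced by $a_i s_{\chi_i}$.
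This replacement does not change $\wt T_\bchi$, and so it does not change $V_\bchi$.
Applying (1) twice, we see that $V_\bchi > 0$ and that $\bchi$ has a regular zero for
the original section.
\end{proof}

The bundle $\ov T_\bchi$ need not be nef, and the height for $\ov H_m$ need not be small
at the small values of $s$. Nevertheless, we have equidistribution.

\begin{Theorem}
\label{thm:equi}
Let $\{x_j\}$ be a generic sequence with $h_s(x_j) \to 0$.
If $V_\bchi > 0$, then
\[
\lim_{j \to \infty} \int \varphi \, d\delta_{x_j} =
\frac{1}{V_\bchi} \int \varphi \, d\mu_\bchi
\]
for every continuous function $\varphi$ with compact support on $S(\CC)$.
\end{Theorem}

\begin{proof}
We omit the subscript $\bchi$. The heights of $x_j$ for $\ov N$ and $\ov T$ tend to $0$.
Since $\omega^{r+1} = 0$, Theorem~\ref{thm:YZ}~(4) shows that a geometric intersection
number of integrable bundles vanishes if more than $r$ of its factors are $\wt N$.
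Thus, for a fixed integrable $\ov F$,
\begin{equation}
\label{eq:geom}
\wt H_m^n = \binom nr V m^r + O(m^{r-1}), \qquad \wt H_m^{n-1} \cdot \wt F = O(m^r).
\end{equation}

\begin{Claim}
\label{claim:equi}
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For every nef $\ov E$, the sequence $\{ h_{\ov E}(x_j) \}$ is bounded.
\item An arithmetic intersection number of integrable bundles vanishes if more than $r$
of its factors are $\ov N$.
\end{enumerate}
\end{Claim}

(a) Put $\ov F = \ov E + \ov M$. By \eqref{eq:geom}, there is a rational number $c > 0$
such that $\wt H_m^n > n c \, \wt H_m^{n-1} \cdot \wt F$ for all large $m$.
Fix such an $m$ with $m > 2/c$. By Theorem~\ref{thm:YZ}~(2), there is a constant $C$
such that, for large $j$,
\[
c \, h_{\ov F}(x_j) \leq h_{\ov H_m}(x_j) + C \leq
m h_{\ov N}(x_j) + h_{\ov T}(x_j) + \frac c2 h_{\ov F}(x_j) + C .
\]
Since $0 \leq h_{\ov E} \leq h_{\ov F}$, this proves (a).

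\medskip
(b) Let $\ov E$ be nef with $\wt E^n > 0$. By (a) and Theorem~\ref{thm:YZ}~(3),
\[
(m \ov N + \ov E)^{n+1} \leq (n+1) (m \wt N + \wt E)^n \liminf_j h_{\ov E}(x_j) = O(m^r).
\]
The left side is a polynomial in $m$ with non-negative coefficients.
Hence $\ov N^a \cdot \ov E^{n+1-a} = 0$ for $a > r$.
We may take for $\ov E$ the sum of any finitely many nef bundles and an ample hermitian
model. This gives (b) for nef factors, and the general case follows by linearity.

\medskip
We return to the theorem. We may assume that $\varphi$ is smooth.
Let $a = V^{-1} \int \varphi \, d\mu$, and fix $\eta > 0$.
Write $\OO(\varphi - a + \eta) = \ov E - \ov F$ with $\ov E$ and $\ov F$ nef.
Using $\omega^{r+1} = 0$ again, we have
\[
\ov H_m^n \cdot (\ov E - \ov F) = \int (\varphi - a + \eta) \, c_1(\ov H_m)^n
= \binom nr V \eta \, m^r + O(m^{r-1}).
\]
For rational $\tau$ with $0 < \tau \leq 1$, Claim~\ref{claim:equi}~(b) gives
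\begin{multline*}
(\ov H_m + \tau \ov E)^{n+1} - (n+1) (\ov H_m + \tau \ov E)^n \cdot \tau \ov F \\
= \ov H_m^{n+1} + (n+1) \tau \, \ov H_m^n \cdot (\ov E - \ov F) + O(\tau^2 m^r),
\end{multline*}
where the implied constant depends on neither $\tau$ nor $m$.
Moreover, $\ov H_m^{n+1} \geq 0$ by \eqref{eq:Hm}.
So we can fix $\tau$ such that this expression is positive for all large $m$.
For each such $m$, Theorem~\ref{thm:YZ}~(2) shows that
\[
h_{\ov H_m}(x_j) + \tau \Bigl( \int \varphi \, d\delta_{x_j} - a + \eta \Bigr) \geq 0
\]
for all large $j$. By Claim~\ref{claim:equi}~(a), we have
$\limsup_j h_{\ov H_m}(x_j) = O(1/m)$.
Letting $m \to \infty$ and then $\eta \to 0$, we obtain
$\liminf_j \int \varphi \, d\delta_{x_j} \geq a$.
The same argument applies to $-\varphi$.
\end{proof}

\begin{Corollary}
\label{cor:relations}
Suppose that $n > 0$, and that $s$ is non-degenerate and has dense small values.
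Then $\{ c \in \RR^t \mid \lambda_c = 0 \text{ on } S(\CC) \}$ has dimension at least
$t - k$.
\end{Corollary}

\begin{proof}
Since $S$ has only countably many closed subsets, there is a generic sequence $\{x_j\}$
with $h_s(x_j) \to 0$. By Proposition~\ref{prop:measure}, some $\bchi$ has a regular
zero $x_0$. Write $w_i = w_{\chi_i}$ and $\theta_i = \operatorname{Im} w_i$.
We work in a small chart with coordinates $(\xi, w_1, \ldots, w_k)$ around $x_0$, and
we denote by $R$ the submanifold $\{ \operatorname{Re} w_i = 0 \text{ for all } i \}$.
In this chart, $R$ is the support of $\mu_\bchi$.

Let $\chi$ be any character. Since $h_s(x_j) \to 0$, we have
$\int |\lambda_\chi| \, d\delta_{x_j} \to 0$.
By Theorem~\ref{thm:equi}, $\lambda_\chi$ vanishes on $R$.
So $w_\chi = \sqrt{-1}\, \theta$ on $R$, with a real function
$\theta = \theta(\xi, \theta_1, \ldots, \theta_k)$.

Fix $i$ and a large integer $l$, and let $\bchi'$ be obtained from $\bchi$ by replacing
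$\chi_i$ with $l \chi_i + \chi$. Then $x_0$ is a regular zero of $\bchi'$.
The zero manifold of $\bchi'$ contains $R$ and has the same dimension, so the two agree
near $x_0$. There, by Proposition~\ref{prop:measure}~(1), $\mu_{\bchi'}$ is a positive
constant multiple of
\[
\Bigl( l + \frac{\partial \theta}{\partial \theta_i} \Bigr) \mu_\bchi .
\]
But $\mu_{\bchi'}/V_{\bchi'} = \mu_\bchi/V_\bchi$ by Theorem~\ref{thm:equi}.
Hence $\partial \theta / \partial \theta_i$ is a real constant $c_i$ near $x_0$.
In particular, it does not depend on the leaf.

On each leaf near $x_0$, the holomorphic function $w_\chi - \sum_i c_i w_i$ is therefore
a purely imaginary constant on an open subset of $(\sqrt{-1}\,\RR)^k$.
So it equals this constant on the leaf. Taking real parts, we get
$\lambda_\chi = \sum_i c_i \lambda_{\chi_i}$ near $x_0$, and then on $S(\CC)$ by real
analyticity. Thus the functions $\lambda_\chi$ span a space of dimension at most $k$.
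\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}

\subsection{Preliminaries on monodromy}

Let $Y$ be a smooth irreducible locally closed subvariety of $S_\CC$, and $y \in Y(\CC)$.
Let $\Gamma_Y$ be the identity component of the Zariski closure of the monodromy group
of $\VV|_Y$, and $\fg_Y \subseteq \End(\VV_y)$ its Lie algebra.
The variation $\VV$ is admissible and graded-polarizable, so the following results apply.

\begin{Theorem}
\label{thm:hodge}
\begin{enumerate}
\item {\rm (\cite{De2})} The image of $\Gamma_Y$ in $\operatorname{GL}(H)$ is
semisimple. A rational local subsystem of a polarizable variation of pure Hodge
structures on $S$ is a subvariation if it is a Hodge substructure at one point.
\item {\rm (\cite{SZ}, \cite{An})} The monodromy invariants of $\VV|_Y$ form a constant
subvariation, and $\fg_Y$ is a mixed Hodge substructure of $\End(\VV_y)$.
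\item {\rm (Ax--Schanuel, \cite{Ch}, \cite{GK})} The local period map of $\VV|_Y$ at $y$
takes values in the orbit $\check D = \Gamma_Y(\CC) \cdot F^0_y$.
Let $Z$ be an irreducible analytic germ at $y$ that is Zariski dense in $Y$.
If the period map sends $Z$ into an irreducible algebraic subvariety $\Sigma$ of
$\check D$, then
\[
\dim Y - \dim Z \geq \dim \check D - \dim \Sigma .
\]
\end{enumerate}
\end{Theorem}

We also use that subvariations and morphisms of the variations $H_1(\,\cdot\,,\QQ)$ come
from abelian subschemes and from homomorphisms up to isogeny (\cite[\S4.4]{De2}).
By rigidity, these are defined over $\Qbar$.

Write $H^\vee = \Hom(H, \QQ(1)) = H_1(A^\vee_y, \QQ)$, and put
\[
\fu_Y = \gr_{-1} \fg_Y \subseteq H \oplus (H^\vee)^t, \qquad
\fz_Y = W_{-2} \fg_Y \subseteq \QQ(1)^t,
\]
\[
X(Y) = \{ \chi \in \ZZ^t \mid \chi(\fz_Y) = 0 \}.
\]
With a suitable sign in the identification of $H^\vee$, an element of $\fu_Y$ records
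the translations of the logarithms of $P$ and of the $Q_{\epsilon_i}$
(\cite[\S10.2]{De3}).
If we pass to a quotient of $G$, then $\fg_Y$ maps onto the new Lie algebra by a
morphism of mixed Hodge structures. By strictness, $\fu_Y$ and $\fz_Y$ map onto their
counterparts. In particular, $\chi \in X(Y)$ if and only if the push-out by $\chi$ has
$\fz_Y = 0$.

The next lemma is proved by separating the holomorphic and antiholomorphic variables
before applying monodromy, a device also used in \cite{KuRel}.

\begin{Lemma}
\label{lem:unitary}
If $c \in \RR^t$ and $\lambda_c = 0$ on $Y(\CC)$, then $c \in X(Y) \otimes \RR$.
\end{Lemma}

\begin{proof}
We may assume that $c \neq 0$. We work in the quotient of $\VV_\RR$ by the kernel of $c$
on $W_{-2,\RR}$. It has dimension $\dim H + 2$, and $F^0$ has half this dimension.
Since $\lambda_c(y) = 0$, the vector $e = e_0 - b(y) \in F^0_y$ is real in this quotient.
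Let $\wt Y$ be the universal cover of $Y(\CC)$. The condition
\[
F^0_{y'} \cap \ov{F^0_y} \neq 0
\]
on $(y',y) \in \wt Y \times \wt Y$ is the vanishing of a determinant which is
holomorphic in $y'$ and antiholomorphic in $y$.
It holds on the diagonal, and hence everywhere.
So $\gamma F^0_y \cap \ov{F^0_y} \neq 0$ for all $\gamma$ in the monodromy group, and
then for all $\gamma \in \Gamma_Y(\CC)$.

Suppose that $c(z) \neq 0$ for some $z \in \fz_Y$, and take $\gamma = \exp z$.
Put $F' = F^0_y \cap W_{-1,\CC}$, so that
$W_{-1,\CC} = F' \oplus \ov{F'} \oplus \CC z(e)$. Then
\[
\gamma F^0_y = \CC (e + z(e)) \oplus F' \quad\text{and}\quad
\ov{F^0_y} = \CC e \oplus \ov{F'}
\]
have intersection zero, a contradiction.
Thus $c$ annihilates $\fz_Y$, which is a rational subspace.
\end{proof}

For the rest of this subsection, we assume the following.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Alph{enumi})}
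\item The section $s$ has dense small values, and $P$ generates $A$.
\item The Zariski closure of the monodromy group of $\VV$ on $S$ is connected, and
$A[3]$ is constant.
\end{enumerate}

\begin{Lemma}
\label{lem:onto}
The projection $\fu_S \to H$ is surjective.
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:hodge}, its image is the homology of an abelian subscheme $B$.
Let $P'$ be the image of $P$ in $A/B$. The monodromy Lie algebra of $\VV(P')$ has
$W_{-1} = 0$, so it is semisimple. Hence $\VV(P')$ has an invariant vector lifting
$1 \in \gr_0$. As the invariants form a constant variation, a non-zero multiple of $P'$
is a constant section of a constant abelian subscheme of $A/B$.
The N\'eron--Tate height of this section is the same in all fibers, and it is bounded by
a constant multiple of $h_s$. So it is zero, and $P'$ is torsion.
Since $P$ generates $A$, we get $B = A$.
\end{proof}

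We call $Y$ {\em generic} if it is not contained in a proper closed subset of $S$
defined over $\Qbar$. The next proposition constructs the quotient needed for the
induction.

\begin{Proposition}
\label{prop:descent}
Let $Y$ be generic.
\begin{enumerate}
\item The image of $\fu_Y \to H$ is the homology $H_B$ of an abelian subscheme $B$ of
$A$.
\item Let $\pi : A \to A' = A/B$ be the quotient, and $P' = \pi(P)$.
For each $\chi \in X(Y)$, there are $m \geq 1$, an isotropic $f : A \to A^\vee$ and a
section $Q'$ of $A'^\vee$ such that
\[
m Q_\chi = f(P) + \pi^\vee(Q').
\]
Moreover, let $s' = s_\chi^{\otimes m} \otimes \rho_f(P)^{-1}$, which is a section of
the pull-back of the Poincar\'e bundle of $A'$ by $(P',Q')$. Then the variation attached
to $(A',P',Q',s')$ is locally constant on $Y$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Spread $Y$ out over $\Qbar$. We obtain smooth irreducible varieties $U$ and
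$\mathcal Y \subseteq S \times U$ such that $\mathcal Y \to U$ is topologically locally
trivial and has $Y$ as a fiber. Since $Y$ is generic, $\mathcal Y \to S$ is dominant.
So the image of $\pi_1(\mathcal Y)$ has finite index in $\pi_1(S)$.
The image of $\pi_1(Y)$ is normal in $\pi_1(\mathcal Y)$.
Hence $\Gamma_Y$ is normal in $\Gamma_S$.
By (B), $\fu_Y$ is stable under the monodromy of $S$.
By Theorem~\ref{thm:hodge}, it is a subvariation on $S$, and (1) follows.

\medskip
(2) Pushing out by $\chi$, we may assume that $t = 1$ and $\fz_Y = 0$.
This does not change $B$. Let $u' \in W_{-1} \fg_S$ have class $(a', \ell') \in \fu_S$.
By Lemma~\ref{lem:onto}, $a'$ can be any element of $H$.
For $u \in \fg_Y$, the bracket $[u,u']$ lies in $W_{-1} \fg_Y$, and its component in $H$
is $u(a')$. Therefore
\begin{equation}
\label{eq:HB}
\fg_Y \cdot H \subseteq H_B .
\end{equation}
If $u \in W_{-1} \fg_Y$ has class $(a,\ell)$, then $[u,u'] \in \fz_Y = 0$, which says
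that
\begin{equation}
\label{eq:isotropic}
\ell(a') = \ell'(a).
\end{equation}
In particular, $a = 0$ implies $\ell = 0$. So $\fu_Y$ is the graph of a morphism of
variations $\phi : H_B \to H^\vee$, and \eqref{eq:isotropic} shows that
$\phi(a)(a')$ is symmetric on $H_B \times H_B$.

Choose a complementary subvariation $H = H_B \oplus H''$. Let
$\beta : H \otimes H \to \QQ(1)$ be the symmetric form that equals $\phi$ on
$H_B \otimes H$ and vanishes on $H'' \otimes H''$. It is a morphism of variations.
So, for some $m \geq 1$, the form $m\beta$ is induced by a homomorphism
$f : A \to A^\vee$. Up to sign, the first Chern class of $\PP$ is the form
$\ell(a') - \ell'(a)$, which vanishes on the graph of $f$.
Thus $(1,f)^*\PP$ is algebraically trivial on the fibers. Being symmetric and
rigidified, it has order at most $2$. Doubling $m$, we may assume that $f$ is isotropic.

Put $R = m Q_\chi - f(P)$. Let $\VV'$ be the variation attached to $(A,P,R,s')$, and let
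$\fg'_Y$, $\fu'_Y$ and $\fz'_Y$ be the corresponding objects.

\begin{Claim}
\label{claim:lift}
The subspace $\fg'_Y \cdot \VV'_y$ is a mixed Hodge substructure of $W_{-1} \VV'_y$ that
maps isomorphically onto $H_B$.
\end{Claim}

Consider the extension of $A$ by $\Gm^2$ with classes $(m Q_\chi, f(P))$, together with
its section $(s_\chi^{\otimes m}, \rho_f(P))$. The first coordinate character
annihilates its $\fz_Y$ by assumption. So does the second, by Lemma~\ref{lem:unitary},
because $\rho_f$ has norm $1$. Its $\fu_Y$ consists of the triples
$(a, m\phi(a), f(a))$ with $a \in H_B$, and $f(a) = m\phi(a)$.
Pushing out by the difference of the two characters, we get
\[
\fz'_Y = 0 \quad\text{and}\quad \fu'_Y = H_B \oplus 0 .
\]
Now $\fg'_Y \cdot \VV'_y$ is the image of the morphism of mixed Hodge structures
$\fg'_Y \otimes \VV'_y \to \VV'_y$. By strictness, it can be computed on the graded
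pieces. The piece $\gr_0 \fg'_Y$ acts trivially on $\gr_0$ and $\gr_{-2}$.
Hence the image has $\gr_0 = \gr_{-2} = 0$, and its $\gr_{-1}$ is
$\fg_Y \cdot H + H_B$. This equals $H_B$ by \eqref{eq:HB}, and the claim is proved.

\medskip
By the claim, the extension of $B_y$ by $\Gm$ defined by $R(y)$ splits up to isogeny.
In other words, the image of $R(y)$ in $B_y^\vee$ is torsion for every $y \in Y(\CC)$.
As $Y(\CC)$ is not a countable union of proper closed subsets, a non-zero multiple of
this section of $B^\vee$ vanishes on $Y$. Since $Y$ is generic, it vanishes on $S$.
Replacing $m$ and $f$ by a common multiple, we get $R = \pi^\vee(Q')$ for a section $Q'$
of $A'^\vee$.

The variation attached to $(A',P',Q',s')$ is then the quotient of $\VV'$ by a mixed
Hodge substructure lifting $H_B$. Such a lifting is unique, because $H_B$ and $\QQ(1)$
have different weights. By Claim~\ref{claim:lift}, it is $\fg'_Y \cdot \VV'_y$.
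So the quotient has finite monodromy on $Y$, and it is locally constant by
Theorem~\ref{thm:hodge}~(2).
\end{proof}

\begin{Corollary}
\label{cor:ribet}
We have $X(S) \subseteq \Lambda(s)$.
\end{Corollary}

\begin{proof}
Let $\chi \in X(S)$, and apply Proposition~\ref{prop:descent} to $Y = S_\CC$.
By Lemma~\ref{lem:onto}, $A' = 0$. Thus $m Q_\chi = f(P)$, and
$s_\chi^{\otimes m} = \alpha \rho_f(P)$ with a constant $\alpha \in \Qbar^\times$.
Since $\rho_f$ has norm $1$ at all places, the Weil height of $\alpha$ is at most a
constant multiple of $h_s(x)$ for every $x$. Hence $\alpha$ is a root of unity, and we
remove it by replacing $m$ and $f$ by a common multiple.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use induction on $n = \dim S$. If $n = 0$, then $s$ is torsion, and
$r(s) = t(s) = 0$. Let $n > 0$.
We replace $s$ by a multiple, $A$ by an abelian subscheme, and $S$ by a connected finite
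\'etale cover. These operations affect neither the hypothesis nor the numbers $r(s)$ and
$t(s)$. So we may assume (A) and (B).

First, suppose that $s$ is non-degenerate.
By Corollary~\ref{cor:relations} and Lemma~\ref{lem:unitary},
\[
\rank X(S) \geq t - (n - r(s)).
\]
By Corollary~\ref{cor:ribet}, the same bound holds for $\rank \Lambda(s)$.
This is the required inequality.

\medskip
Next, suppose that $s$ is degenerate.
On the open set where $b$ has maximal rank, its local fibers are complex manifolds of
positive dimension. Choose a point $x$ of this open set that lies on no proper closed
subset of $S$ defined over $\Qbar$. Let $Z$ be the connected local fiber through $x$,
and $Y$ the smooth locus of its Zariski closure. Then $Y$ is generic and $\dim Y > 0$.
Let $B$ be as in Proposition~\ref{prop:descent}, let $d$ be its relative dimension, and
put $t' = \rank X(Y)$. We shall show that
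\begin{equation}
\label{eq:dimY}
\dim Y \geq d + t - t' .
\end{equation}

Take $y \in Z \cap Y$. The flat vector $e = e_0 - b(x)$ lies in $F^0$ at every point of
$Z$. So the period map sends the germ of $Z$ at $y$ into an irreducible component
$\Sigma$ of $\{ F \in \check D \mid e \in F \}$ passing through $F^0_y$.
The codimension of $\Sigma$ in $\check D$ is at least the rank of the differential of
these equations, that is, the rank of
\[
\fg_{Y,\CC} \longrightarrow \VV_{y,\CC}/F^0_y = \Lie G_y, \qquad u \longmapsto u(e).
\]
This map sends $\fz_{Y,\CC}$ onto a subspace of $\Lie \Gm^t$ of dimension $t - t'$.
Modulo $\Lie \Gm^t$, it sends $W_{-1} \fg_{Y,\CC}$ onto $\Lie B_y$.
Hence its rank is at least $d + t - t'$, and Theorem~\ref{thm:hodge}~(3) gives
\eqref{eq:dimY}.

Choose a basis $\chi_1, \ldots, \chi_{t'}$ of $X(Y)$. Let $m_i$, $f_i$, $Q'_i$ and
$s'_i$ be given by Proposition~\ref{prop:descent} for $\chi_i$.
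We equip $A' = A/B$ with a polarization and, by (B), with a level $3$ structure.
The data $(A', P', (Q'_i), (s'_i))$ define a morphism
\[
\psi : S \longrightarrow \mathcal M
\]
over $\Qbar$. Here $\mathcal M$ is the fiber product, over the universal abelian
variety, of $t'$ copies of the Poincar\'e torsor.
Let $S'$ be the smooth locus of the closure of $\psi(S)$.
It carries an extension of an abelian scheme by $\Gm^{t'}$ with a tautological section
$\sigma$.

By Proposition~\ref{prop:descent}~(2), $\psi$ is constant on $Y$.
Since $Y$ is generic, it meets the open set on which the fibers of $\psi$ have dimension
$n - \dim S'$. Therefore
\begin{equation}
\label{eq:dimS}
\dim S' \leq n - \dim Y < n .
\end{equation}
We have $\Vert s'_i \Vert_v = \Vert s_{\chi_i} \Vert_v^{m_i}$ at every place, and the
N\'eron--Tate height of $P'$ is at most a constant multiple of that of $P$.
So $h_\sigma \circ \psi \leq C h_s$ for a constant $C$, and $\sigma$ has dense small
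values.

We compare the invariants of $s$ and $\sigma$.
The Betti map of $P'$ is the reduction of $b_P$ modulo $H_{B,\RR}$, so
$r(s) \leq r(\sigma) + d$. The section $P'$ generates $A'$.
Let $(a_1, \ldots, a_{t'}) \in \Lambda(\sigma)$, with integer $m'$ and isotropic
homomorphism $f'$. Then $\sum_i a_i m_i \chi_i$ belongs to $\Lambda(s)$, with integer
$m'$ and isotropic homomorphism $m' \sum_i a_i f_i + \pi^\vee f' \pi$.
Hence $\rank \Lambda(\sigma) \leq \rank \Lambda(s)$, that is,
$t(s) \leq t(\sigma) + t - t'$.
By \eqref{eq:dimY}, \eqref{eq:dimS} and the induction hypothesis,
\[
n \geq \dim S' + \dim Y \geq r(\sigma) + t(\sigma) + d + t - t' \geq r(s) + t(s).
\]
This proves Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollaries~\ref{cor:main} and \ref{cor:curve}}

In every case of Corollary~\ref{cor:main}, the section $s$ has dense small values.
We may again assume (A) and (B). By Theorem~\ref{thm:main}, it is enough to see that
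$r(s) = g(s)$.

In case (1), the torsion values of $P$ are Zariski dense.
By \cite[Theorem~1.3]{GH}, a generating section with this property has a Betti map of
generic rank $2g(s)$.

In cases (2) and (3), suppose that $r(s) < g(s)$.
By \cite[Theorem~1.1]{Ga}, after a finite cover of $S$ there is a quotient $A' = A/B$
such that the image of $P(S)$ in the universal abelian variety, under the modular map of
$A'$, has dimension less than the relative dimension of $A'$.
Over the smooth locus of the closure of this image, the tautological section generates
the abelian scheme and has dense small values.
This contradicts the relative Bogomolov conjecture for abelian schemes, which proves (3).
In case (2), this abelian scheme becomes isogenous to a fiber product of elliptic
schemes over a finite cover of a dense open subset.
For such fiber products the conjecture is the main theorem of \cite{KuRel}.
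This proves Corollary~\ref{cor:main}.

\medskip
Finally, suppose that Corollary~\ref{cor:curve} fails.
Then $s$ has dense small values, and we may assume (A) and (B) with $A \neq 0$.
Since $\dim S = 1$ and $t(s) > 0$, Theorem~\ref{thm:main} gives $r(s) = 0$.
So the unique real vector in $F^0 \VV(P)$ lifting $1 \in \gr_0$ is flat, and hence
invariant under monodromy. Then the projection $\fu_S \to H$ is zero, contrary to
Lemma~\ref{lem:onto}. \qed

\begin{Remark}
The Ribet sections cannot be left out of the definition of $t(s)$.
Let $E$ be an elliptic curve with complex multiplication, and $f : E \to E^\vee$ a
non-zero isotropic homomorphism. Take $S = E$, $A = E \times S$, $t = 1$, $P(x) = x$,
$Q(x) = f(x)$ and $s = \rho_f(P)$. Then $h_s(x) = \hat h_L(x)$, so the torsion values
are dense, although $s$ generates a group of dimension $2$.
This is the example of \cite{Be}. Here $g(s) = 1$ and $t(s) = 0$, and the inequality of
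Corollary~\ref{cor:main} is an equality.
\end{Remark}

\begin{Remark}
The proof of Theorem~\ref{thm:main} uses no case of the relative conjectures for abelian
schemes, and no lower bound for the size of Galois orbits.
The only thing missing from the full relative Bogomolov conjecture for semiabelian
schemes is the equality $r(s) = g(s)$, which concerns the section $P$ of $A$ alone.
\end{Remark}

\end{document}
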